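\documentclass{article}

\usepackage{amsmath,amssymb,amsfonts,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\numberwithin{equation}{section}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\II}{\mathop{\mathrm{II}}\nolimits}
\newcommand{\Vol}{\mathop{\mathrm{Vol}}\nolimits}
\newcommand{\tr}{\mathop{\mathrm{tr}}\nolimits}
\newcommand{\curl}{\mathop{\mathrm{curl}}\nolimits}
\newcommand{\Div}{\mathop{\mathrm{div}}\nolimits}
\renewcommand{\Re}{\mathop{\mathrm{Re}}\nolimits}
\renewcommand{\Pr}{\mathop{\mathrm{Pr}}\nolimits}
\newcommand{\hk}{\mathbin{\lrcorner}}

\title{Parabolic systems and the Laplacian flow on\\
$G_2$-manifolds with boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We first consider a quasilinear parabolic system with mixed boundary
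conditions. We then use it to construct the Laplacian flow of closed
$G_2$-structures on a compact manifold with boundary. The flow exists for a
short time, is unique, and preserves the boundary 3-form up to
diffeomorphism. As an application, we show that a torsion-free
$G_2$-structure whose boundary is strictly mean-convex in Donaldson's sense
is dynamically stable and is a local maximum of Hitchin's volume functional.
Flat examples show that local maximality fails for general boundaries.
\end{abstract}

\section{Introduction}

This paper grew out of the wish to have a heat flow for Donaldson's boundary
value problem in $G_2$-geometry. Our first task is to construct such a flow
on a compact 7-manifold $M$ with boundary $\partial M$. The second is to
decide whether solutions of the boundary value problem locally maximize
volume. We begin with the background of these two questions.

A $G_2$-structure is a 3-form $\varphi$ of a certain open algebraic type. It
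determines a Riemannian metric, and hence a volume $\Vol(\varphi)$. If
$\varphi$ is closed, its torsion is the 2-form $\tau=d^*\varphi$. When
$\tau=0$, the metric is Ricci-flat and has holonomy in $G_2$. Suppose for a
moment that $M$ is closed. N.~Hitchin~\cite{H} showed that the torsion-free
structures are the critical points of $\Vol$ in a cohomology class, and that
the Hessian is negative-definite transverse to the diffeomorphism orbit. The
corresponding ascending flow is R.~Bryant's Laplacian flow~\cite{B},
\begin{align}\label{flow}
\frac\partial{\partial t}\varphi=\Delta_\varphi\varphi=d\tau,\qquad d\varphi=0.
\end{align}
R.~Bryant and F.~Xu~\cite{BX} proved short-time existence and uniqueness.
J.~Lotay and Y.~Wei~\cite{LW1,LW2} developed the analytic theory and showed
that every torsion-free structure on a closed manifold is dynamically
stable. Recent work includes $C^0$ stability~\cite{LL} and short-time
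existence on asymptotically conical manifolds~\cite{Kh}. None of these
results allows a boundary.

Now let $\iota:\partial M\to M$ be the inclusion of a nonempty boundary.
Given a closed $G_2$-structure $\hat\varphi$, consider the set
\begin{align}\label{class}
\mathcal C(\hat\varphi)=\{G_2\text{-structures }\hat\varphi+d\beta\,|\,
\beta\in\Omega^2(M),\ \iota^*\beta=0\}.
\end{align}
Its elements all induce the same 3-form on $\partial M$.
S.~Donaldson~\cite{D1,D2} proposed to look for a torsion-free structure in
$\mathcal C(\hat\varphi)$, that is, for a critical point of $\Vol$ on this
set. He proved that the problem is elliptic modulo diffeomorphisms and has a
finite-dimensional obstruction space. He also raised the question of whether
a solution must be a local maximum with vanishing obstruction space, as in
the closed case. Special situations are treated in~\cite{D1}. To our
knowledge, the general question has remained open, and no boundary value
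problem for~\eqref{flow} has been shown to be well-posed on a general $M$.

We supplement~\eqref{flow} with the boundary condition
\begin{align}\label{BC}
\tau(Y,\nu\times Y)=0,\qquad Y\in T\partial M.
\end{align}
Here, $\nu$ is the outward unit normal and $\times$ is the cross product of
$\varphi$. Theorem~\ref{thm_flow} states that
problem~\eqref{flow}--\eqref{BC} has a solution starting from any closed
$G_2$-structure $\hat\varphi$, and that this solution is unique up to a
diffeomorphism. No convexity or compatibility is required of $\hat\varphi$.
After a time-dependent diffeomorphism, the solution stays in
$\mathcal C(\hat\varphi)$.

The method comes from A.~Pulemotov's work~\cite{P} on the Ricci flow. He
applies DeTurck's trick~\cite{DT} with a Dirichlet condition in a subbundle
over $\partial M$ and a Neumann-type condition in its complement. The
DeTurck vector field is tangent to $\partial M$ but is allowed to be nonzero
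there. As a result, a boundary tensor (for him, the second fundamental form)
is preserved only up to pullback. This freedom is what the Laplacian flow
needs: the seemingly natural condition $\iota^*\tau=0$ consists of fourteen
equations, and sliding along $\partial M$ removes six of them,
leaving~\eqref{BC}. We carry out the scheme for the potential $\beta$
in~\eqref{class}. Our Neumann-type condition is the gauge condition
of~\cite{D1}. It is oblique, and the coefficients of our system depend on
$\nabla\beta$, so the existence theorem of~\cite{P} does not apply as
stated. Section~\ref{sec_par} derives a substitute from classical linear
theory. Section~\ref{sec_flow} constructs the flow.

Section~\ref{sec_vol} addresses Donaldson's question. Let $\II$ be the
second fundamental form of $\partial M$ and $H$ its trace. We consider
torsion-free structures $\varphi_0$ such that
\begin{align}\label{convex}
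H+\II(e,e)+\II(\nu\times e,\nu\times e)>0
\end{align}
for all unit vectors $e$ tangent to $\partial M$. This is weaker than the
strict mean-convexity introduced in~\cite{D2}. Theorem~\ref{thm_stable}
shows that every closed $G_2$-structure near such a $\varphi_0$, even one
with different boundary values, flows to a torsion-free structure. It also
shows that $\varphi_0$ is a strict local maximum of $\Vol$ on
$\mathcal C(\varphi_0)$ modulo diffeomorphisms. Without a hypothesis on
$\partial M$, the answer to the question is negative.
Proposition~\ref{prop_ex} exhibits flat solutions whose Hessians have
arbitrarily many positive directions, and a flat solution that is not
isolated modulo diffeomorphisms fixing $\partial M$.

\section{Parabolic systems with mixed boundary conditions}\label{sec_par}

In this section, $M$ is a compact Riemannian $n$-manifold with boundary and
outward unit normal $\nu$. Let $E$ be a vector bundle over $M$ with a metric
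and a compatible connection $\nabla$. Throughout the paper, we identify
vectors with covectors, sum over repeated indices, and understand smoothness
up to $\partial M$. We fix $q>n+2$ and set $\alpha=1-\frac{n+2}q$. On
space-time, $C^{m+\alpha}$ denotes the parabolic H\"older space.

\subsection{Formulation of the existence results}

Let $L=-\nabla^j\nabla_j+K$, where $K$ is the sum of a smooth endomorphism
of $E$ and an integral operator with smooth kernel. We study the problem
\begin{align}\label{par}
\frac\partial{\partial t}u+Lu
=a^{jk}(x,t,u,\nabla u)\nabla_j\nabla_ku+b(x,t,u,\nabla u),
\qquad u(\cdot,0)=0.
\end{align}
The $a^{jk}$ are endomorphisms of $E$. The maps $a$ and $b$ are defined when
$t\in[0,T_0]$ and $|u|_1=|u|+|\nabla u|$ does not exceed a fixed positive
number. They are assumed smooth for $t>0$. We write $\partial a$ and
$\partial b$ for their derivatives in $(u,\nabla u)$.

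Let $W$ be a subbundle of $E|_{\partial M}$. Let $B=B^j\nabla_j+B^0$ be an
operator with smooth time-independent coefficients taking sections of $E$ to
sections of $W^\bot$. The boundary conditions are
\begin{align}\label{parBC}
\Pr_Wu=0,\qquad Bu=0\qquad\text{on }\partial M.
\end{align}
We assume that, for every real $\xi$ tangent to $\partial M$ and every
$\mu\in\mathbb C$ with $\Re\mu>0$ and $|\mu|\ge|\xi|$,
\begin{align}\label{LS}
(i\xi+\mu\nu)_jB^j\quad\text{is injective on }W^\bot\otimes\mathbb C.
\end{align}

\begin{theorem}\label{thm_par}
Suppose $a$ is continuous, $a(x,0,0,0)=0$, and $|\partial a|\le\Lambda$ for
a constant $\Lambda$. Suppose $|b|+|\partial b|\le k(x,t)$ with $k\in L^q$.
Then, for some $T>0$, problem~\eqref{par}--\eqref{parBC} has a solution
$u\in W^{2,1}_q(M\times(0,T))$. It lies in $C^{1+\alpha}(M\times[0,T])$ and
is smooth on $M\times(0,T]$. If $a$ and $b$ do not depend on $t$, then
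\begin{align}\label{weighted}
|\nabla^mu|\le Ct^{\frac{1+\alpha-m}2},\qquad m=2,3.
\end{align}
\end{theorem}

\begin{proposition}\label{prop_long}
Suppose $L$, subject to~\eqref{parBC}, has no eigenvalues with
$\Re\lambda\le0$. Given $\Lambda$, there are $\epsilon_1,C>0$ with the
following property. If $a$ and $b$ do not depend on $t$ and
\begin{align*}
|\partial a|\le\Lambda,\qquad
|a(x,0,0)|+|b|+|\partial b|\le\epsilon\le\epsilon_1,
\end{align*}
then~\eqref{par}--\eqref{parBC} has a solution for all $t\ge0$ satisfying
the conclusions of Theorem~\ref{thm_par} for every finite $T$. It converges
exponentially in every $C^m(M)$ to a stationary solution $u_\infty$ with
$|u_\infty|_1\le C\epsilon$.
\end{proposition}

\subsection{Linear systems}

For $T\in(0,\infty]$, let $\mathcal W_T$ be the space of
$u\in W^{2,1}_q(M\times(0,T))$ that satisfy~\eqref{parBC} and vanish at
$t=0$. It embeds in $C^{1+\alpha}$ with a constant independent of $T$;
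see~\cite[Chapter~II, Lemma~3.3]{LSU}. In particular,
\begin{align}\label{embed}
\sup|u|_1\le C\min\{1,T^{\frac\alpha2}\}\|u\|_{\mathcal W_T}.
\end{align}

Consider the heat equation in the half-space $\langle x,\nu\rangle\le0$. Its
decaying modes with $\Re\lambda\ge0$ and $(\lambda,\xi)\ne0$ are
$u_0e^{\lambda t+\langle i\xi+\mu\nu,x\rangle}$, where
$\mu=\sqrt{\lambda+|\xi|^2}$. We have $\Re\mu>0$ and $|\mu|\ge|\xi|$.
Thus,~\eqref{LS} implies the complementing condition for~\eqref{parBC}.
Parabolicity and the complementing condition survive small changes of the
leading coefficients. The following classical facts therefore apply.

\begin{lemma}\label{lem_lin}
\begin{enumerate}
\item
For $T\le1$, the operator
$\frac\partial{\partial t}-\nabla^j\nabla_j:\mathcal W_T\to L^q$ has an
inverse bounded independently of $T$.
\item
There is $\epsilon_0>0$ such that the following holds. Let $u\in W^{2,1}_q$
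satisfy~\eqref{parBC} and
$\frac\partial{\partial t}u-\nabla^j\nabla_ju-a^{jk}\nabla_j\nabla_ku=f$ in
a backward parabolic cylinder, which may meet $\partial M$. If
$|a|\le\epsilon_0$ and $a,f\in C^{m+\alpha}$, then $u\in C^{m+2+\alpha}$ in
any smaller concentric cylinder, with norm at most
$C(\|f\|_{C^{m+\alpha}}+\sup|u|)$. The constant depends on $a$ through
$\|a\|_{C^{m+\alpha}}$ and stays bounded when the background geometry is
magnified.
\item
If $L$ has no eigenvalues with $\Re\lambda\le0$, then
$\frac\partial{\partial t}+L-\delta:\mathcal W_\infty\to L^q$ is invertible
for some $\delta\in(0,1)$.
\end{enumerate}
\end{lemma}

Statements 1 and 2 are V.~Solonnikov's $L^q$ and Schauder theory~\cite{So}.
They pass from domains to bundles by a partition of unity, as
in~\cite[Section~2.3]{P}. Statement~1 implies that $-L$ generates an
analytic semigroup on $L^q(M)$ with compact resolvent and maximal regularity
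on finite intervals. Under the hypothesis of statement~3, this semigroup
decays exponentially, so maximal regularity extends to the half-line;
see~\cite[Section~3.5]{PS}.

\subsection{Proofs of the existence results}

Let $N(u)$ be the right-hand side of the equation in~\eqref{par}. We will
use the pointwise inequality
\begin{align}\label{Lip}
|N(u)-N(v)|\le|a(x,t,u,\nabla u)|\,|\nabla^2(u-v)|
+(\Lambda|\nabla^2v|+k)|u-v|_1.
\end{align}

\begin{proof}[Proof of Theorem~\ref{thm_par}]
By~\eqref{embed} and~\eqref{Lip}, the Lipschitz constant of $N-K$ from the
unit ball of $\mathcal W_T$ to $L^q$ tends to 0 with $T$. So does
$\|N(0)\|_{L^q}$. Hence
$(\frac\partial{\partial t}-\nabla^j\nabla_j)^{-1}(N-K)$ is a contraction of
this ball for small $T$. Let $u$ be its fixed point. We may assume
$|a|\le\epsilon_0$ along $u$. If $u$ is $C^{m+1+\alpha}$ for $t>0$, then $a$
and $b-Ku$ are $C^{m+\alpha}$ there. Lemma~\ref{lem_lin} and induction show
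that $u$ is smooth for $t>0$.

To prove~\eqref{weighted} at $(x,t)$, put $r=\sqrt t$ and, in a chart,
$\tilde u(y,s)=r^{-1}u(x+ry,r^2s)$. Since $u$ vanishes initially, the
$C^{1+\alpha}$ norm of $\tilde u$ on the unit cylinder is at most
$Cr^\alpha$. The rescaled equation has leading coefficients bounded in
$C^\alpha$ and right-hand side $r(b-Ku)$. Applying statement~2 of
Lemma~\ref{lem_lin} with $m=0$ and then $m=1$, we bound the $C^{3+\alpha}$
norm of $\tilde u$ near $(0,1)$ by $Cr^\alpha$. This gives~\eqref{weighted}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_long}]
The operator $L$ is an isomorphism from the $W^2_q$ sections
satisfying~\eqref{parBC} to $L^q(M)$. By~\eqref{Lip} and the contraction
principle, the equation $Lu_\infty=N(u_\infty)$ has a solution with
$\|u_\infty\|_{W^2_q}\le C\epsilon$. We seek $u$ in the form
$(1-e^{-t})u_\infty+e^{-\delta t}w$ with $w\in\mathcal W_\infty$. The
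equation becomes
\begin{align*}
\Big(\frac\partial{\partial t}+L-\delta\Big)w
=e^{\delta t}(N(u)-N(u_\infty))+e^{(\delta-1)t}(L-1)u_\infty.
\end{align*}
The norm of $\mathcal W_\infty$ controls $|w|_1$ in both $L^\infty$ and
$L^q_tL^\infty_x$. By~\eqref{Lip}, the right-hand side has $L^q$ norm at
most $C\epsilon$ at $w=0$, and Lipschitz constant at most $C(\epsilon+R)$ on
the ball of radius $R$. For small $R$ and $\epsilon_1$, we obtain a solution
along which $|a|\le\epsilon_0$. It converges to $u_\infty$ exponentially in
$C^1$. The regularity argument in the previous proof applies and bounds all
derivatives of $u$ uniformly for $t\ge1$. Interpolation completes the proof.
\end{proof}

\section{The Laplacian flow}\label{sec_flow}

From now on, $M$ is a compact connected 7-manifold with nonempty boundary,
and $q>9$. We recall some algebra from~\cite{B}. A $G_2$-structure
$\varphi$ and its Hodge dual $\psi$ are given, in a suitable oriented
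orthonormal frame, by
\begin{align*}
\varphi&=e^{123}+e^{145}+e^{167}+e^{246}-e^{257}-e^{347}-e^{356},\\
\psi&=e^{4567}+e^{2367}+e^{2345}+e^{1357}-e^{1346}-e^{1256}-e^{1247}.
\end{align*}
Both forms have comass 1. The cross product is defined by
$\langle X\times Y,Z\rangle=\varphi(X,Y,Z)$ and satisfies
\begin{align}\label{cross}
\langle X\times Y,Z\times U\rangle=\langle X,Z\rangle\langle Y,U\rangle
-\langle X,U\rangle\langle Y,Z\rangle+\psi(X,Y,Z,U).
\end{align}
We set $(\curl X)_k=\varphi_{kab}\nabla_aX_b$. A 2-form splits orthogonally
as $\beta=\beta_7+\beta_{14}$, where $\beta_7$ has the form $X\hk\varphi$
and $*(\varphi\wedge\beta)=2\beta_7-\beta_{14}$. If $d\varphi=0$, then
$\tau=d^*\varphi=-*d\psi$ satisfies $\tau=\tau_{14}$.

For a 3-form $\gamma$, define a function $s(\gamma)$ and a 1-form
$p(\gamma)$ by
\begin{align*}
s(\gamma)=\langle\gamma,\varphi\rangle,\qquad
p(\gamma)=*(\varphi\wedge\gamma),\qquad\text{so that}\quad
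p(\gamma)(Y)=-\langle\gamma,Y\hk\psi\rangle.
\end{align*}
The irreducible components of $\gamma$ are $\gamma_1=\frac17s\varphi$,
$\gamma_7=\frac14*(p\wedge\varphi)$, and a remainder $\gamma_{27}$. When
$\varphi$ varies in the direction $\gamma$, the volume form varies by
$\frac13\gamma\wedge\psi$, and $\psi$ varies by $*J\gamma$, where
\begin{align}\label{J}
J\gamma=\tfrac43\gamma_1+\gamma_7-\gamma_{27}
=-\gamma+\tfrac13s\varphi+\tfrac12*(p\wedge\varphi).
\end{align}
Every $\gamma$ can be written as $A_{ad}\,e^a\wedge(e_d\hk\varphi)$. The
metric then varies by $2A^{\mathrm{sym}}=A+A^{\mathsf T}$, and
\begin{align}\label{A}
s=3\tr A,\qquad p_k=-2\varphi_{kad}A_{ad},\qquad
|\gamma_1+\gamma_{27}|^2=2|A^{\mathrm{sym}}|^2+(\tr A)^2.
\end{align}
If $\varphi$ is torsion-free, it is parallel, and the Lie derivative
$\mathcal L_X\varphi$ corresponds to $A_{ad}=\nabla_aX_d$.

\subsection{Formulation of the existence and uniqueness theorem}

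A closed $G_2$-structure $\hat\varphi$ need not satisfy~\eqref{BC}, so we
cannot expect a solution to be smooth at $t=0$. As in P.~Gianniotis's
work~\cite{G} on the Ricci flow, the initial value will be attained modulo
diffeomorphisms.

Let $\varphi$ be a smooth solution of~\eqref{flow}--\eqref{BC} on
$M\times(0,T]$. Given a smooth family of diffeomorphisms $F_t$ of $M$,
$t\in(0,T]$, define $\bar\varphi$ and $X$ by
$\varphi(t)=F_t^*\bar\varphi(t)$ and
$\frac\partial{\partial t}F_t=-X\circ F_t$. Then
$\frac\partial{\partial t}\bar\varphi=d(\tau(\bar\varphi)+X\hk\bar\varphi)$.
We say that $\varphi$ \emph{starts from} $\hat\varphi$ if $F_t$ can be
chosen so that:
\begin{enumerate}
\item
The form $\bar\varphi$ extends continuously to $M\times[0,T]$ with
$\bar\varphi(0)=\hat\varphi$.
\item
The field $X$ and the first spatial derivatives of $\bar\varphi$ lie in
$L^q(M\times(0,T))$.
\item
We have $\iota^*(\tau(\bar\varphi)+X\hk\bar\varphi)=0$ for $t>0$.
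\end{enumerate}

\begin{theorem}\label{thm_flow}
Let $\hat\varphi$ be a smooth closed $G_2$-structure on $M$.
\begin{enumerate}
\item
For some $T>0$, problem~\eqref{flow}--\eqref{BC} has a solution $\varphi$ on
$M\times(0,T]$ starting from $\hat\varphi$. One can choose $F_t$ so that
$\bar\varphi(t)\in\mathcal C(\hat\varphi)$ and $F_t$ converges in $C^1$, as
$t\to0$, to a $C^1$ diffeomorphism $F_0$. In particular,
$\varphi(t)\to F_0^*\hat\varphi$ uniformly, and $\iota^*\varphi(t)$ is the
pullback of $\iota^*\hat\varphi$ by $F_t|_{\partial M}$.
\item
Two solutions starting from $\hat\varphi$ differ, on their common time
interval, by a smooth time-independent diffeomorphism. Two solutions that
are smooth on $M\times[0,T]$ and agree at $t=0$ are equal.
\end{enumerate}
\end{theorem}

\begin{remark}
The variation of $\Vol$ in a direction $d\beta$ with $\iota^*\beta=0$ is
$\frac13\int_M\langle\beta,\tau\rangle$. Since $\tau$ is orthogonal to
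$X\hk\varphi$, our solutions satisfy
\begin{align}\label{mono}
\frac d{dt}\Vol(\varphi(t))=\frac13\int_M|\tau|^2.
\end{align}
\end{remark}

\subsection{The DeTurck gauge and forms over the boundary}

The formula $IY=\nu\times Y$ defines an orthogonal almost complex structure
on $\partial M$ with fundamental form $\omega=\iota^*(\nu\hk\varphi)$. For
tangent vectors,~\eqref{cross} gives
\begin{align}\label{type}
\psi(\nu,Y,Z,U)=\varphi(IY,Z,U)=\varphi(Y,Z,IU).
\end{align}
The form $\rho=\iota^*\varphi$ is the real part of a complex volume form.
Condition~\eqref{BC} says that the $(1,1)$ part of $\iota^*\tau$ vanishes.

\begin{lemma}\label{lem_bd}
Let $\varphi$ be a closed $G_2$-structure.
\begin{enumerate}
\item
Condition~\eqref{BC} holds if and only if $\iota^*(\tau+X\hk\varphi)=0$ for
some vector field $X$ along $\partial M$. This $X$ is unique and tangent to
$\partial M$.
\item
If $Z$ is a vector field on $M$ with $d(Z\hk\varphi)=0$ and
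$\iota^*(Z\hk\varphi)=0$, then $Z=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $X=h\nu+Y$ with $Y$ tangent, then
$\iota^*(X\hk\varphi)=h\omega+Y\hk\rho$. The map $Y\mapsto Y\hk\rho$ is an
isomorphism onto the real forms of type $(2,0)+(0,2)$. Moreover,
$\langle\iota^*\tau,\omega\rangle=\langle\tau,\nu\hk\varphi\rangle=0$.
Statement~1 follows. In statement~2, the same formula shows that $Z=0$ on
$\partial M$. Also, $\mathcal L_Z\varphi=0$, so $Z$ is a Killing field. A
Killing field vanishing on a hypersurface is zero.
\end{proof}

Fix a closed background $G_2$-structure $\varphi_0$ with metric $g_0$. In
the rest of the paper, $\nabla$, $d^*$, $\Delta=dd^*+d^*d$, $s$, $p$, $J$,
type decompositions, and norms refer to $\varphi_0$ unless we say otherwise.
We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the $L^2(M)$ product and norm.
If $\varphi$ has metric $g$ and Christoffel symbols $\Gamma$, set
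\begin{align*}
V^k(\varphi)=g^{ab}\big(\Gamma^k_{ab}-(\Gamma_0)^k_{ab}\big),\qquad
\sigma(\varphi)=\tau(\varphi)+V(\varphi)\hk\varphi.
\end{align*}
The tensors $g$ and $\psi$ are equivariant algebraic functions of $\varphi$.
Hence $\sigma(\varphi)=\Sigma(\varphi)\nabla\varphi$, where
$\Sigma(\varphi)$ is a linear map depending smoothly on the value of
$\varphi$. The gauge-fixed problem is
\begin{align}\label{DT}
\frac\partial{\partial t}\bar\varphi=d\sigma(\bar\varphi),\qquad
\iota^*\sigma(\bar\varphi)=0,\qquad\bar\varphi(0)=\hat\varphi.
\end{align}
The next lemma is a version, at the level of 2-forms, of the linearization
computed in~\cite{BX}.

\begin{lemma}\label{lem_symbol}
For every closed 3-form $\gamma$,
\begin{align*}
\Sigma(\varphi_0)\nabla\gamma=-d^*\gamma+\tfrac12dp(\gamma)+R\gamma,
\end{align*}
where $R$ is a bundle map that vanishes if $\varphi_0$ is torsion-free.
\end{lemma}

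\begin{proof}
We drop the subscript 0 and omit terms containing $\nabla\varphi_0$, which
make up $R\gamma$. The left-hand side is then $\tau'+V'\hk\varphi$, where
primes denote variations in the direction $\gamma$. We have
$d^**(p\wedge\varphi)=-*(dp\wedge\varphi)=dp-(\curl p)\hk\varphi$.
So~\eqref{J} yields
\begin{align*}
\tau'=d^*J\gamma=-d^*\gamma+\tfrac12dp-U\hk\varphi,\qquad
U=\tfrac13\nabla s+\tfrac12\curl p.
\end{align*}
It remains to see that $U=V'$. Using~\eqref{cross} and~\eqref{A}, we find
\begin{align*}
V'_k&=\nabla_bA_{bk}+\nabla_bA_{kb}-\nabla_k\tr A,\\
U_k&=\nabla_k\tr A-\nabla_bA_{kb}+\nabla_bA_{bk}-\psi_{kbad}\nabla_bA_{ad},\\
\langle d\gamma,e^k\wedge\varphi\rangle
&=2\nabla_k\tr A-2\nabla_bA_{kb}-\psi_{kbad}\nabla_bA_{ad}.
\end{align*}
Thus, $U_k-V'_k=\langle d\gamma,e^k\wedge\varphi\rangle=0$.
\end{proof}

For a 2-form $\beta$, define
\begin{align}\label{eta}
\eta(\beta)=d^*\beta+\tfrac12p(d\beta)=\tfrac32d^*\beta_{14}.
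\end{align}
The second equality holds because
$p(d\beta)=-*d(\varphi_0\wedge\beta)=-d^*(2\beta_7-\beta_{14})$. We will
solve~\eqref{DT} by means of the problem
\begin{align}\label{pot}
\frac\partial{\partial t}\beta&=\sigma(\hat\varphi+d\beta)-d\eta(\beta),
\qquad\beta(0)=0,\\
\label{potBC}
\iota^*\beta&=0,\qquad\iota^*\eta(\beta)=0.
\end{align}
By Lemma~\ref{lem_symbol}, the equation in~\eqref{pot} is the same as
\begin{align}\label{pot2}
\frac\partial{\partial t}\beta+\Delta\beta
=\big(\Sigma(\hat\varphi+d\beta)-\Sigma(\varphi_0)\big)\nabla d\beta
+\Sigma(\hat\varphi+d\beta)\nabla\hat\varphi+R\,d\beta.
\end{align}
The Weitzenb\"ock formula puts it in the form~\eqref{par} with
$E=\Lambda^2T^*M$. Conditions~\eqref{potBC} have the form~\eqref{parBC} with
$W=\{\beta\,|\,\nu\hk\beta=0\}$ and $B\beta=\nu\wedge\eta(\beta)$.

\begin{lemma}\label{lem_LS}
These $W$ and $B$ satisfy~\eqref{LS}.
\end{lemma}

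\begin{proof}
An element of $W^\bot\otimes\mathbb C$ is $\nu\wedge Y$ with $Y$ tangent to
$\partial M$. The symbol of $\eta$ at $i\xi+\mu\nu$ sends it to a covector
with tangential part
\begin{align*}
-\mu Y-\tfrac i2\psi_0(\cdot,\xi,\nu,Y).
\end{align*}
The real linear map $Y\mapsto\psi_0(\cdot,\xi,\nu,Y)$ has norm at most
$|\xi|$, and so does its complexification. The displayed covector therefore
has length at least $(|\mu|-\frac12|\xi|)|Y|\ge\frac12|\mu||Y|$.
\end{proof}

Uniqueness will rest on the following G\aa rding inequality.

\begin{lemma}\label{lem_Garding}
There are $c,C>0$ such that every 3-form $\gamma$ with $\iota^*\gamma=0$
satisfies
\begin{align*}
\|d\gamma\|^2+\|d^*\gamma\|^2-\tfrac12(dp(\gamma),d^*\gamma)
\ge c\|\nabla\gamma\|^2-C\|\gamma\|^2.
\end{align*}
\end{lemma}

\begin{proof}
Use boundary normal coordinates and a fine partition of unity, and freeze
the coefficients. This reduces the claim to the case of a compactly
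supported $\gamma$ on a closed half-space with a constant $G_2$-structure.
There, $\|d\gamma\|^2+\|d^*\gamma\|^2=\|\nabla\gamma\|^2$. On the boundary,
$\gamma=\nu\wedge\theta$ for a tangential 2-form $\theta$. Since
$|\nu\hk Y\hk\psi_0|^2=2|Y|^2$ for tangent $Y$, we have
$|p(\gamma)|\le\sqrt2|\theta|$. Let $\mathcal F$ be the unitary Fourier
transform in the tangential variables. Integration by parts gives
\begin{align*}
|(dp,d^*\gamma)|=\Big|\int_{\mathbb R^6}\langle dp,\theta\rangle\Big|
\le\sqrt2\int_{\mathbb R^6}|\xi|\,|\mathcal F\theta|^2\,d\xi
\le\sqrt2\,\|\nabla\gamma\|^2.
\end{align*}
The last step uses $|\xi||v(0)|^2\le\int_0^\infty(|v'|^2+|\xi|^2|v|^2)$.
Thus, the inequality holds on the half-space with $c=1-1/\sqrt2$ and $C=0$.
\end{proof}

\subsection{Proof of the existence and uniqueness theorem}

\begin{proof}[Proof of Theorem~\ref{thm_flow}]
Take $\varphi_0=\hat\varphi$. By~\eqref{pot2} and Lemma~\ref{lem_LS},
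Theorem~\ref{thm_par} provides a solution $\beta$
of~\eqref{pot}--\eqref{potBC}. For small $T$, the form
$\bar\varphi=\hat\varphi+d\beta$ is a $G_2$-structure. It is continuous up
to $t=0$, and $\nabla\bar\varphi\in L^q$. Applying $d$ to~\eqref{pot} gives
the first equation in~\eqref{DT}. Pulling~\eqref{pot} back to $\partial M$
gives
\begin{align*}
\iota^*\sigma(\bar\varphi)
=\frac\partial{\partial t}\iota^*\beta+d\iota^*\eta(\beta)=0.
\end{align*}
By Lemma~\ref{lem_bd}, $\bar\varphi$ satisfies~\eqref{BC}, and
$V=V(\bar\varphi)$ is tangent to $\partial M$. Hence the problem
\begin{align}\label{ODE}
\frac\partial{\partial t}F_t=-V\circ F_t
\end{align}
with $F_T=\mathrm{id}$ defines smooth diffeomorphisms of $M$ for
$t\in(0,T]$. The family $\varphi=F_t^*\bar\varphi$
solves~\eqref{flow}--\eqref{BC} and starts from $\hat\varphi$.
Estimate~\eqref{weighted} gives $|V|+|\nabla V|\le Ct^{-1+\frac\alpha2}$,
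which is integrable. So the $F_t$ are uniformly bi-Lipschitz and converge in
$C^1$ as $t\to0$. Statement~1 is proved.

For statement~2, we recover the gauge by the harmonic map heat flow,
following~\cite{Ha}. Let $\varphi$ be any solution starting from
$\hat\varphi$, with associated $F_t$, $\bar\varphi$, and $X$. Let $\bar g$
be the metric of $\bar\varphi$. Consider the problem
\begin{align*}
\frac\partial{\partial t}G=\Delta_{\bar g,g_0}G+dG(X),\qquad
G_t|_{\partial M}=\mathrm{id},\qquad G_0=\mathrm{id},
\end{align*}
where $\Delta_{\bar g,g_0}G$ is the tension field. Extend $(M,g_0)$ past its
boundary and write $G_t(x)=\exp_xu(x,t)$. We obtain a Dirichlet problem of
the form~\eqref{par} for the vector field $u$, with
$a^{jk}=\bar g^{jk}-g_0^{jk}$ and $k=C(1+|\nabla\bar\varphi|+|X|)$.
Theorem~\ref{thm_par} solves it for a short time. The map $G_t$ fixes
$\partial M$ and is $C^1$-close to the identity, so it is a diffeomorphism
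of $M$.

Put $\tilde\varphi=(G_t)_*\bar\varphi$. This form is continuous up to $t=0$,
and $\nabla\tilde\varphi\in L^q$. Since
$(\Delta_{\bar g,g_0}G)\circ G^{-1}=-V(\tilde\varphi)$, the composition
$G_t\circ F_t$ solves~\eqref{ODE} with $V=V(\tilde\varphi)$. On
$\partial M$, we have $V(\tilde\varphi)=X$. It follows that $\tilde\varphi$
solves~\eqref{DT}.

Now apply this construction to two solutions $\varphi_1,\varphi_2$, and set
$\gamma=\tilde\varphi_1-\tilde\varphi_2$. Then $d\gamma=0$ and
$\iota^*\gamma=0$. The boundary condition in~\eqref{DT} gives
\begin{align*}
\frac12\frac d{dt}\|\gamma\|^2
=\big(\sigma(\tilde\varphi_1)-\sigma(\tilde\varphi_2),d^*\gamma\big).
\end{align*}
By Lemma~\ref{lem_symbol},
\begin{align*}
\big|\sigma(\tilde\varphi_1)-\sigma(\tilde\varphi_2)
+d^*\gamma-\tfrac12dp(\gamma)\big|
\le C|\tilde\varphi_1-\hat\varphi||\nabla\gamma|+\tilde k|\gamma|,
\end{align*}
where $\tilde k=C(1+|\nabla\tilde\varphi_2|)$. The coefficient of
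$|\nabla\gamma|$ is uniformly small for small $t$. The H\"older and Sobolev
inequalities yield
\begin{align*}
\int_M\tilde k|\gamma||\nabla\gamma|
\le C\|\tilde k\|_{L^q(M)}\|\gamma\|^{1-\frac7q}
\|\gamma\|_{W^1_2}^{1+\frac7q}.
\end{align*}
Using Lemma~\ref{lem_Garding} and Young's inequality, we conclude that
\begin{align*}
\frac d{dt}\|\gamma\|^2
\le C\Big(1+\|\tilde k\|_{L^q(M)}^{\frac{2q}{q-7}}\Big)\|\gamma\|^2.
\end{align*}
The coefficient is integrable in $t$ because $\frac{2q}{q-7}<q$. Since
$\gamma(0)=0$, we get $\tilde\varphi_1=\tilde\varphi_2$ for a short time.
The two families $G_t\circ F_t$ then solve the same equation~\eqref{ODE}.
Consequently, $\varphi_1=\Theta^*\varphi_2$ for a short time, with $\Theta$
a fixed smooth diffeomorphism.

A solution that is smooth at $t=0$ starts from its initial value with
$F_0=\mathrm{id}$: extend the field $X$ of Lemma~\ref{lem_bd} smoothly to
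$M$ and integrate it. For two such solutions, letting $t\to0$ shows that
$\Theta=\mathrm{id}$. Applying this at the last time up to which
$\varphi_1$ and $\Theta^*\varphi_2$ agree, we see that they agree on their
whole common interval.
\end{proof}

\section{The volume functional}\label{sec_vol}

In this section, the background $\varphi_0$ is torsion-free. By~\eqref{J},
the Hessian of $\Vol$ at $\varphi_0$ is $\frac13Q$, where
\begin{align}\label{Q}
Q(\gamma)=(J\gamma,\gamma)
=\int_M\Big(-|\gamma|^2+\tfrac13|s(\gamma)|^2+\tfrac12|p(\gamma)|^2\Big).
\end{align}
Complex-valued tensors will be needed. We extend $(\cdot,\cdot)$, $Q$, and
norms in the Hermitian way, and all other products complex-linearly. Our
convention is $\II(Y,Z)=\langle\nabla_Y\nu,Z\rangle$, so $H=\tr\II=6$ for
the unit ball.

\subsection{Formulation of the stability results}

\begin{theorem}\label{thm_stable}
Let $\varphi_0$ be a torsion-free $G_2$-structure satisfying~\eqref{convex}.
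There is $\epsilon>0$ such that the following statements hold for every
smooth closed $G_2$-structure $\hat\varphi$ with
$\|\hat\varphi-\varphi_0\|_{C^1}<\epsilon$.
\begin{enumerate}
\item
The solution of~\eqref{flow}--\eqref{BC} starting from $\hat\varphi$ exists
for all $t>0$. It converges exponentially in every $C^m(M)$ to the pullback,
by a diffeomorphism, of a torsion-free element of $\mathcal C(\hat\varphi)$.
\item
If $\hat\varphi\in\mathcal C(\varphi_0)$, this element is $\varphi_0$, and
$\Vol(\hat\varphi)\le\Vol(\varphi_0)$. Equality holds only if $\hat\varphi$
is the pullback of $\varphi_0$ by a diffeomorphism fixing $\partial M$
pointwise.
\end{enumerate}
\end{theorem}

\begin{remark}
The form $\tilde\rho=\iota^*(\nu\hk\psi_0)$ is determined by
$\rho=\iota^*\varphi_0$ and the orientation. Strict mean-convexity in the
sense of~\cite{D2} means that $d\tilde\rho$ is a positive $(2,2)$-form, so
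it is a condition on the boundary data alone. On a complex 2-plane $\Pi$
tangent to $\partial M$, we have $d\tilde\rho=(\tr_\Pi\II)\psi_0$. The
left-hand side of~\eqref{convex} is $\tr_\Pi\II+\tr_{\Pi'}\II$ for two such
planes through $e$. Hence the theorem applies to every solution of
Donaldson's problem with strictly mean-convex data. We do not claim
that~\eqref{convex} is optimal.
\end{remark}

Some hypothesis on the boundary is necessary.

\begin{proposition}\label{prop_ex}
\begin{enumerate}
\item
For every $m$, there exist a compact $M$, a flat torsion-free $\varphi_0$,
and an $m$-dimensional space of 2-forms $\beta$ supported in the interior of
$M$ on which $Q(d\beta)$ is positive-definite. In particular, $\varphi_0$ is
not a local maximum of $\Vol$ on $\mathcal C(\varphi_0)$.
\item
There exist a compact $M$ and a smooth curve $\varphi_\epsilon$,
$\epsilon\in\mathbb R$, of flat torsion-free structures in
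$\mathcal C(\varphi_0)$, no two of which are related by a diffeomorphism
fixing $\partial M$ pointwise. The tangent to this curve at $\varphi_0$ is
not of the form $\mathcal L_Z\varphi_0$ with $Z|_{\partial M}=0$.
\end{enumerate}
\end{proposition}

\begin{remark}
In statement~1, there are structures in $\mathcal C(\varphi_0)$ arbitrarily
close to $\varphi_0$ with larger volume. By~\eqref{mono}, the flow starting
from them cannot converge to $\varphi_0$, even modulo diffeomorphisms. On a
closed manifold, this is impossible by~\cite{LW2}. The structures in
statement~2 are related by diffeomorphisms that move the points of
$\partial M$.
\end{remark}

\subsection{The Hessian and the linearized flow}

On a closed manifold, one finds the sign of $Q$ by removing the components
$\gamma_1$ and $\gamma_7$ with a Lie derivative~\cite{H,B}. We will remove
them by solving a boundary value problem for the Dirac operator. The
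boundary condition is a modification of the MIT bag condition, whose use
together with a Reilly formula is familiar from~\cite{HMR}.

For a pair $u=(f,X)$ consisting of a complex function and a complex vector
field, set
\begin{align*}
Du=(-\Div X,\nabla f+\curl X),\qquad
\gamma_u=\mathcal L_X\varphi_0-\tfrac12*(df\wedge\varphi_0).
\end{align*}
The formally self-adjoint operator $D$ is the Dirac operator of $\varphi_0$;
see~\cite{Ka}. By~\eqref{A},
\begin{align}\label{sp}
Du=\big(-\tfrac13s(\gamma_u),-\tfrac12p(\gamma_u)\big).
\end{align}
Along $\partial M$, write $X=h\nu+Y$ with $Y$ tangent, and consider the
conditions
\begin{align}\label{bag}
f=i\kappa h,\qquad IY=iY.
\end{align}
The MIT bag condition corresponds to $\kappa=1$. We need $\kappa=2$.

\begin{lemma}\label{lem_Reilly}
If $u$ satisfies~\eqref{bag} with $\kappa=2$, then
\begin{align}\label{Reilly}
Q(\gamma_u)=\|\nabla f\|^2+\int_{\partial M}
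\Big(2H|h|^2+\tfrac12H|Y|^2+\II(Y,\bar Y)\Big).
\end{align}
\end{lemma}

\begin{proof}
We drop the subscript 0 and put $A_{ab}=\nabla_aX_b$. By~\eqref{J}
and~\eqref{A}, the integrand of $Q(\gamma_u)$ is
$2|\Div X|^2-2|A^{\mathrm{sym}}|^2+|\nabla f+\curl X|^2$. Expanding
$|\curl X|^2$ with~\eqref{cross}, we rewrite it as
\begin{align}\label{expand}
|\nabla f|^2+2\big(|\Div X|^2-A_{ab}\bar A_{ba}\big)
+2\Re\langle\curl X,\nabla\bar f\rangle+\psi_{abcd}A_{ab}\bar A_{cd}.
\end{align}
The last three terms are divergences. Below, $e_c$ runs over an orthonormal
frame of $\partial M$, and $Se_c=\nabla_{e_c}\nu$.

Since the metric is Ricci-flat,
\begin{align}\label{R1}
\int_M\big(|\Div X|^2-A_{ab}\bar A_{ba}\big)
&=\int_{\partial M}\big(\bar h\Div X-\langle\nabla_{\bar X}X,\nu\rangle\big)
\notag\\
&=\int_{\partial M}\big(H|h|^2+\II(Y,\bar Y)
+2\Re(\bar h\Div_{\partial M}Y)\big).
\end{align}
The symmetry of $S$ gives
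$\langle\curl X,\nu\rangle=\varphi(\nu,e_c,\nabla_cY)=-\Div_{\partial M}(IY)$.
As $\Div\curl X=0$, we obtain
\begin{align}\label{R2}
\int_M\langle\curl X,\nabla\bar f\rangle
=-i\int_{\partial M}\bar f\Div_{\partial M}Y
=-2\int_{\partial M}\bar h\Div_{\partial M}Y.
\end{align}

Let $U_c$ be the tangential part of $\nabla_c\bar Y$. By the first Bianchi
identity and the symmetry of $S$, the last term of~\eqref{expand} integrates
to $\int_{\partial M}\psi(\nu,Y,e_c,U_c)$. Differentiating
$\nu\times\bar Y=-i\bar Y$ shows that $(I+i)U_c$ is the tangential part of
$-Se_c\times\bar Y$. Using~\eqref{type} and then~\eqref{cross}, we find
\begin{align}\label{R3}
2\psi(\nu,Y,e_c,U_c)&=\varphi(Y,e_c,(I+i)U_c)\notag\\
&=-\langle Y\times e_c,Se_c\times\bar Y\rangle
+\varphi(\nu,Y,e_c)\varphi(\nu,Se_c,\bar Y)\notag\\
&=\big(H|Y|^2-\II(Y,\bar Y)\big)-\II(Y,\bar Y).
\end{align}
Insert~\eqref{R1}, \eqref{R2}, and~\eqref{R3} into the integral
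of~\eqref{expand}. The terms with $\Div_{\partial M}Y$ cancel,
and~\eqref{Reilly} remains.
\end{proof}

\begin{lemma}\label{lem_Hess}
Assume~\eqref{convex}. If $\iota^*\beta=0$, then $Q(d\beta)\le0$. Equality
holds only if $d\beta=\mathcal L_Z\varphi_0$ with $Z|_{\partial M}=0$.
\end{lemma}

\begin{proof}
Summing~\eqref{convex} over a unitary frame gives $4H>0$. A unit vector $Y$
with $IY=iY$ has the form $(e-iIe)/\sqrt2$, and then
$2\II(Y,\bar Y)=\II(e,e)+\II(Ie,Ie)$. So the right-hand side
of~\eqref{Reilly} is nonnegative. It vanishes only if $X|_{\partial M}=0$
and $f$ is constant, in which case $f=0$ by~\eqref{bag}.

We claim that $D$ is invertible under~\eqref{bag} with $\kappa=2$. Its
symbol is
\begin{align*}
c(\zeta)(f,X)=(-\langle\zeta,X\rangle,f\zeta+\zeta\times X),\qquad
c(\zeta)^2=-\langle\zeta,\zeta\rangle.
\end{align*}
For a unit vector $\xi$ tangent to $\partial M$, the decaying solutions of
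the half-space problem correspond to the 4-dimensional kernel of
$c(i\xi+\nu)$. Conditions~\eqref{bag} have rank 4. Suppose an element of
this kernel satisfies them with $\kappa\in[1,2]$. The scalar and normal
components of $c(i\xi+\nu)u=0$ read $h+i\langle\xi,Y\rangle=0$ and
$f+\langle\xi,Y\rangle=0$. Hence $f=-ih$, which forces $f=h=0$. What remains
is $Y=-\xi\times Y$. Then $|Y|^2=-\varphi_0(\xi,Y,\bar Y)$ is purely
imaginary, so $Y=0$.

Thus, the boundary value problem is elliptic for all $\kappa\in[1,2]$. It is
Fredholm, its index is independent of $\kappa$, and smooth data give smooth
solutions; see~\cite[Chapter~XX]{Ho} and~\cite{BB}. For $\kappa=1$,
conditions~\eqref{bag} say that $c(\nu)u=iu$. The adjoint condition is
$c(\nu)u=-iu$, so complex conjugation identifies the kernel with the
cokernel, and the index is 0. Suppose $\kappa=2$ and $Du=0$.
By~\eqref{Q} and~\eqref{sp}, $Q(\gamma_u)=-\|\gamma_u\|^2$. Comparing
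with~\eqref{Reilly}, we get $f=0$, $X|_{\partial M}=0$, and
$\mathcal L_X\varphi_0=0$. Hence $u=0$, and the claim follows.

Now let $\gamma=d\beta$. By the claim and~\eqref{sp}, there is $u$
satisfying~\eqref{bag} with $\kappa=2$ such that $\chi=\gamma-\gamma_u$ has
$s(\chi)=0$ and $p(\chi)=0$. The form
\begin{align*}
J\gamma_u=*\mathcal L_X\psi_0-\tfrac12*(df\wedge\varphi_0)
=*d\big(X\hk\psi_0-\tfrac12f\varphi_0\big)
\end{align*}
is coclosed. Since $\iota^*\beta=0$, we have $(J\gamma_u,\gamma)=0$, and so
$Q(\chi)=Q(\gamma)+Q(\gamma_u)$. In other words,
\begin{align*}
Q(\gamma)=-\|\chi\|^2-Q(\gamma_u)\le0.
\end{align*}
If equality holds, then $\chi=0$, $f=0$, and $X|_{\partial M}=0$. Take
$Z=X$.
\end{proof}

Let $\mathfrak H$ be the space of closed and coclosed 2-forms $\theta$ with
$\iota^*\theta=0$. It is finite-dimensional and consists of smooth
forms~\cite{Sc}. Let $P$ be the $L^2$ projection onto $\mathfrak H$. We
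define
\begin{align*}
L\beta=\Delta\beta+P\beta_{14}.
\end{align*}

\begin{lemma}\label{lem_spec}
Assume~\eqref{convex}. Then $L$, subject to~\eqref{potBC}, has no
eigenvalues with $\Re\lambda\le0$.
\end{lemma}

\begin{proof}
Suppose $L\beta=\lambda\beta$ with $\Re\lambda\le0$. The form $\beta$ is
smooth by Lemma~\ref{lem_lin}. Let $\tau'=d^*Jd\beta$ and $V'$ be the
variations of $\tau$ and $V$ in the direction $d\beta$. Since
$\tau(\varphi_0)=0$, we have $\tau'=\tau'_{14}$. Put $\eta=\eta(\beta)$ and
$\theta=d\eta+P\beta_{14}$. Then $d\theta=0$ and $\iota^*\theta=0$. By
Lemma~\ref{lem_symbol}, the eigenvalue equation says that
\begin{align}\label{eig}
\theta=\tau'+V'\hk\varphi_0+\lambda\beta.
\end{align}
In particular, $\theta_{14}=\tau'+\lambda\beta_{14}$. Integration by parts
and~\eqref{eta} give $(\tau',\theta)=0$ and
\begin{align*}
\|\theta_{14}\|^2=\lambda(\beta_{14},\theta),\qquad
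(\beta_{14},\theta)=\tfrac23\|\eta\|^2+\|P\beta_{14}\|^2.
\end{align*}
Taking real parts, we get $\theta_{14}=0$. Statement~2 of Lemma~\ref{lem_bd}
then gives $\theta=0$. Therefore, $\eta=0$ and $P\beta_{14}=0$.

Next, $Q(d\beta)=(\tau',\beta)=-\lambda\|\beta_{14}\|^2$. This number is
real, hence nonnegative. By Lemma~\ref{lem_Hess},
$d\beta=\mathcal L_Z\varphi_0$ with $Z|_{\partial M}=0$. It follows that
$\tau'=0$ and $V'=\nabla^j\nabla_jZ$. According to~\eqref{eig}, the form
$(V'+\lambda Z)\hk\varphi_0=\lambda(Z\hk\varphi_0-\beta)$ is closed and has
zero pullback to $\partial M$. So $V'+\lambda Z=0$, and
$\|\nabla Z\|^2=\lambda\|Z\|^2$. This forces $Z=0$.

We now have $d\beta=0$ and $d^*\beta=\eta=0$, that is,
$\beta\in\mathfrak H$. Hence $\|\beta_{14}\|^2=(P\beta_{14},\beta)=0$. One
more application of Lemma~\ref{lem_bd} gives $\beta=0$.
\end{proof}

\subsection{Proofs of the stability results}

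\begin{proof}[Proof of Theorem~\ref{thm_stable}]
Consider the problem
\begin{align}\label{pot3}
\frac\partial{\partial t}\beta
=\sigma(\hat\varphi+d\beta)-d\eta(\beta)-P\beta_{14},\qquad\beta(0)=0,
\end{align}
with boundary conditions~\eqref{potBC}. The equation is~\eqref{pot2} with
$L$ in place of $\Delta$ and $R=0$. Both $\hat\varphi-\varphi_0$ and
$\nabla\hat\varphi$ are $O(\epsilon)$. By Lemma~\ref{lem_spec} and
Proposition~\ref{prop_long}, there is a solution for all $t\ge0$ converging
to a stationary solution $\beta_\infty$. The added term $P\beta_{14}$ is
closed and has zero pullback to $\partial M$. Hence
$\bar\varphi=\hat\varphi+d\beta$ still solves~\eqref{DT}. Define $F_t$
by~\eqref{ODE} with $F_1=\mathrm{id}$. As in the proof of
Theorem~\ref{thm_flow}, $\varphi=F_t^*\bar\varphi$ is a solution starting
from $\hat\varphi$, and $F_t$ has a $C^1$ limit $F_0$.

Let $\varphi_\infty=\hat\varphi+d\beta_\infty$. By~\eqref{pot3}, the form
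$\sigma(\varphi_\infty)$ is closed and has zero pullback to $\partial M$.
Computing in the metric of $\varphi_\infty$, we obtain
\begin{align*}
\|\tau(\varphi_\infty)\|^2=(\sigma(\varphi_\infty),d^*\varphi_\infty)=0.
\end{align*}
Lemma~\ref{lem_bd} then shows that $V(\varphi_\infty)=0$. So
$V(\bar\varphi(t))$ decays exponentially in every $C^m$, and $F_t$ converges
exponentially to a smooth diffeomorphism $F_\infty$. This proves
statement~1.

Suppose $\hat\varphi\in\mathcal C(\varphi_0)$. Then
$\varphi_\infty=\varphi_0+d\tilde\beta$ with $\iota^*\tilde\beta=0$. The
Hodge--Morrey decomposition~\cite{Sc} provides a smooth 1-form $\mu$ with
$\iota^*\mu=0$ such that $\frac32\tilde\beta_{14}-d\mu$ is coclosed.
Subtracting $d\mu$ from $\tilde\beta$, we arrange that
$\eta(\tilde\beta)=0$. The map $\theta\mapsto P\theta_{14}$ on $\mathfrak H$
is the restriction of $L$, so it is bijective. Adding an element of
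$\mathfrak H$, we also arrange that $P\tilde\beta_{14}=0$. The equality
$\sigma(\varphi_\infty)=0$ now reads
\begin{align*}
L\tilde\beta=\big(\Sigma(\varphi_\infty)-\Sigma(\varphi_0)\big)
\nabla d\tilde\beta.
\end{align*}
Since $L$ is invertible and $|\varphi_\infty-\varphi_0|\le C\epsilon$, we
get $\|\tilde\beta\|_{W^2_q}\le C\epsilon\|\tilde\beta\|_{W^2_q}$. Thus,
$\varphi_\infty=\varphi_0$ for small $\epsilon$.

Formula~\eqref{mono} gives $\Vol(\hat\varphi)\le\Vol(\varphi_0)$. If
equality holds, then $\tau=0$ along the flow. In that case, $\varphi(t)$ is
constant, and $V=0$ on $\partial M$ by Lemma~\ref{lem_bd}. Hence
$\hat\varphi=(F_\infty\circ F_0^{-1})^*\varphi_0$, and
$F_\infty\circ F_0^{-1}$ fixes $\partial M$ pointwise. This map is a $C^1$
isometry between smooth metrics, so it is smooth.
\end{proof}

It remains to construct the examples. Both have the form
$M=(\mathbb R/\ell\mathbb Z)\times\mathcal S\times(\mathbb R^4/\mathbb Z^4)$,
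where $\mathcal S$ is a compact surface with boundary immersed in the plane.
The coordinate on the circle is $x_1$, the immersion is $(x_2,x_3)$, and the
coordinates on the torus are $x_4,\ldots,x_7$. We define $\varphi_0$ by the
standard formula with $e^j=dx_j$.

\begin{proof}[Proof of Proposition~\ref{prop_ex}]
For statement~1, let $\mathcal S$ be a torus with a disc removed. It can be
immersed in the plane. Choose closed 1-forms $a=a_2e^2+a_3e^3$ and
$b=b_2e^2+b_3e^3$, supported in the interior of $\mathcal S$, with
$\int_{\mathcal S}a\wedge b=-1$. The Poincar\'e duals of two circles
crossing once will do. Set $c_6=b_3-a_2$, $c_7=a_3+b_2$, and
\begin{align*}
\gamma_0=e^1\wedge(a\wedge e^4+b\wedge e^5)+c_6e^{236}+c_7e^{237}.
\end{align*}
The formulas for $\varphi$ and $\psi$ give $s(\gamma_0)=0$ and
$p(\gamma_0)=-2c_7e^6+2c_6e^7$. Therefore,
\begin{align*}
\langle J\gamma_0,\gamma_0\rangle=-|a|^2-|b|^2+c_6^2+c_7^2
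=-2(a_2b_3-a_3b_2),
\end{align*}
and this function has integral 2 over $\mathcal S$.

Since $x_2$ and $x_3$ are globally defined on $\mathcal S$, Stokes' theorem
shows that $a_2,a_3,b_2,b_3$ have integral 0. So $c_je^{23}=d\mu_j$ for
$j=6,7$, with 1-forms $\mu_j$ supported in the interior of $\mathcal S$. Put
$\mu=\mu_6\wedge e^6+\mu_7\wedge e^7$. For an $\ell$-periodic function
$w(x_1)$, define
\begin{align*}
\beta=w\,(a\wedge e^4+b\wedge e^5)+w'\mu,\qquad\text{so that}\quad
d\beta=w'\gamma_0+w''e^1\wedge\mu.
\end{align*}
The cross term in $Q(d\beta)$ is a multiple of $\int_0^\ell w'w''=0$. Hence
\begin{align*}
Q(d\beta)\ge2\int_0^\ell(w')^2-C\int_0^\ell(w'')^2
\end{align*}
with $C$ independent of $\ell$ and $w$. For large $\ell$, this is
positive-definite on the span of $\sin(2\pi jx_1/\ell)$, $j=1,\ldots,m$.

For statement~2, put $z_1=x_2+ix_3$, $z_2=x_4+ix_5$, and $z_3=x_6+ix_7$. Let
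$\ell=4\pi$, and let $\mathcal S$ be the doubly covered annulus
$z_1=re^{i\vartheta}$ with $r\in[\frac12,1]$ and
$\vartheta\in\mathbb R/4\pi\mathbb Z$. Let $X$ be the real vector field
tangent to the 4-tori whose components $v_2=dz_2(X)$ and $v_3=dz_3(X)$ are
\begin{align*}
(v_2,v_3)=(2r-1)e^{-\frac{i\vartheta}2}
\Big(\cos\frac{x_1}2,\;i\sin\frac{x_1}2\Big).
\end{align*}
We have $\varphi_0=e^1\wedge(e^{23}+e^{45}+e^{67})
+\Re(dz_1\wedge dz_2\wedge dz_3)$. It follows that
\begin{align*}
X\hk\varphi_0=\Re\big((i\bar v_2\,dx_1+v_3\,dz_1)\wedge dz_2
+(i\bar v_3\,dx_1-v_2\,dz_1)\wedge dz_3\big).
\end{align*}
On $\{r=1\}$, the two 1-forms in parentheses are the differentials of
$2ie^{i\vartheta/2}\sin\frac{x_1}2$ and $-2e^{i\vartheta/2}\cos\frac{x_1}2$.
On $\{r=\frac12\}$, they vanish. Thus, $\gamma=\mathcal L_X\varphi_0$
satisfies $\iota^*\gamma=0$. Moreover, $\gamma$ is closed and
$\mathcal L_{e_1}^2\gamma=-\frac14\gamma$. Consequently, $\gamma=d\beta$
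with $\beta=-4e_1\hk\mathcal L_{e_1}\gamma$. Since $e_1$ is tangent to
$\partial M$, we have $\iota^*\beta=0$.

Let $\Theta_\epsilon$ be the flow of $X$, which translates each 4-torus by
$\epsilon X$. Set $\varphi_\epsilon=\Theta_\epsilon^*\varphi_0$. Then
$\frac d{d\epsilon}\varphi_\epsilon=d\Theta_\epsilon^*\beta$, so
$\varphi_\epsilon\in\mathcal C(\varphi_0)$. Suppose
$\varphi_\epsilon=\Xi^*\varphi_{\epsilon'}$ with $\Xi$ fixing $\partial M$
pointwise. The isometry
$\Theta_{\epsilon'}\circ\Xi\circ\Theta_{-\epsilon}$ of $g_0$ fixes the
boundary component $\{r=\frac12\}$ pointwise, so it is the identity. Hence
$(\epsilon'-\epsilon)X$ takes values in $\mathbb Z^4$ on $\{r=1\}$. As $X$
is not constant there, $\epsilon'=\epsilon$. Finally, if
$\gamma=\mathcal L_Z\varphi_0$ with $Z|_{\partial M}=0$, then $X-Z$ is a
Killing field vanishing on $\{r=\frac12\}$. This gives $X=Z$, which is false
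on $\{r=1\}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BB}
\textit{C. B\"ar, W. Ballmann}, Boundary value problems for elliptic
differential operators of first order, Surv. Differ. Geom.~\textbf{17}
(2012), 1--78.

\bibitem{B}
\textit{R.L. Bryant}, Some remarks on $G_2$-structures, Proceedings of
G\"okova Geometry-Topology Conference 2005, G\"okova, 2006, 75--109.

\bibitem{BX}
\textit{R.L. Bryant, F. Xu}, Laplacian flow for closed $G_2$-structures:
short time behavior, arXiv:1101.2004 (2011).

\bibitem{DT}
\textit{D.M. DeTurck}, Deforming metrics in the direction of their Ricci
tensors, J.~Differential Geom.~\textbf{18} (1983), 157--162.

\bibitem{D1}
\textit{S. Donaldson}, An elliptic boundary value problem for $G_2$
structures, Ann. Inst. Fourier~\textbf{68} (2018), 2783--2809.

\bibitem{D2}
\textit{S. Donaldson}, Remarks on $G_2$-manifolds with boundary, Surv.
Differ. Geom.~\textbf{22} (2018), 103--124.

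\bibitem{G}
\textit{P. Gianniotis}, The Ricci flow on manifolds with boundary,
J.~Differential Geom.~\textbf{104} (2016), 291--324.

\bibitem{Ha}
\textit{R.S. Hamilton}, The formation of singularities in the Ricci flow,
Surv. Differ. Geom.~\textbf{2} (1995), 7--136.

\bibitem{HMR}
\textit{O. Hijazi, S. Montiel, A. Rold\'an}, Eigenvalue boundary problems
for the Dirac operator, Comm. Math. Phys.~\textbf{231} (2002), 375--390.

\bibitem{H}
\textit{N. Hitchin}, The geometry of three-forms in six and seven
dimensions, arXiv:math/0010054 (2000).

\bibitem{Ho}
\textit{L. H\"ormander}, The analysis of linear partial differential
operators III, Springer, Berlin, 1985.

\bibitem{Ka}
\textit{S. Karigiannis}, Some notes on $G_2$ and $\mathrm{Spin}(7)$
geometry, Recent advances in geometric analysis, Int. Press,
Somerville,~MA, 2010, 129--146.

\bibitem{Kh}
\textit{I. Khan}, $G_2$-Laplacian flow on complete asymptotically conical
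manifolds, arXiv:2608.26042 (2026).

\bibitem{LSU}
\textit{O.A. Lady\v{z}enskaja, V.A. Solonnikov, N.N. Ural'ceva}, Linear and
quasilinear equations of parabolic type, Amer. Math. Soc., Providence,~RI,
1968.

\bibitem{LL}
\textit{C. Li, Y. Li}, $C^0$ stability of torsion-free $G_2$ structures
along the Laplacian flow, arXiv:2611.26144 (2026).

\bibitem{LW1}
\textit{J.D. Lotay, Y. Wei}, Laplacian flow for closed $G_2$ structures:
Shi-type estimates, uniqueness and compactness, Geom. Funct.
Anal.~\textbf{27} (2017), 165--233.

\bibitem{LW2}
\textit{J.D. Lotay, Y. Wei}, Stability of torsion-free $G_2$ structures
along the Laplacian flow, J.~Differential Geom.~\textbf{111} (2019),
495--526.

\bibitem{PS}
\textit{J. Pr\"uss, G. Simonett}, Moving interfaces and quasilinear
parabolic evolution equations, Birkh\"auser, Cham, 2016.

\bibitem{P}
\textit{A. Pulemotov}, Quasilinear parabolic equations and the Ricci flow on
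manifolds with boundary, J.~Reine Angew. Math.~\textbf{683} (2013),
97--118.

\bibitem{Sc}
\textit{G. Schwarz}, Hodge decomposition: a method for solving boundary
value problems, Lecture Notes in Math.~\textbf{1607}, Springer, Berlin,
1995.

\bibitem{So}
\textit{V.A. Solonnikov}, On boundary value problems for linear parabolic
systems of differential equations of general form, Proc. Steklov Inst.
Math.~\textbf{83} (1965), 1--184.

\end{thebibliography}

\end{document}
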